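\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}

\newcommand{\eps}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\operatorname{poly}}

\begin{document}

\title[Approximate counting at the expansion threshold]{Approximate counting on regular bipartite graphs at the expansion threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every finite spin system we give an FPRAS and a polynomial-time sampling scheme on $d$-regular bipartite graphs with expansion $\Omega(\ln d/d)$. The exponent in the running time does not depend on $d$. The result covers independent sets, proper colorings and the antiferromagnetic Potts model. Previous algorithms for general spin systems needed strong spectral expansion. The order $\ln d/d$ is a threshold: at expansion $\ln d/(12d)$, approximately counting independent sets is already as hard as \#BIS. With no expansion hypothesis, we sample exactly from any spin system on any $d$-regular bipartite graph in expected time $e^{O(n/d)}\poly(n)$. The proofs combine graph containers with an algorithmic form of H\"older's inequality.
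\end{abstract}

\maketitle

\section{Introduction}

A \emph{spin system} on $q$ colors consists of a nonzero symmetric $q\times q$ matrix $H$ of nonnegative rationals and positive rational activities $\lam_1,\dots,\lam_q$. On a graph $G=(V,E)$, a \emph{configuration} $\sigma\colon V\to[q]$ has weight
\[
w(\sigma)=\prod_{v\in V}\lam_{\sigma_v}\prod_{uv\in E}H_{\sigma_u\sigma_v}.
\]
The partition function is $Z_G=\sum_\sigma w(\sigma)$ and the Gibbs measure is $\mu_G=w/Z_G$. Special cases of $Z_G$ include the number $i(G)$ of independent sets, the number of proper $q$-colorings, and the number of homomorphisms to any fixed graph.

Approximating $i(G)$ for bipartite $G$ is the problem \#BIS of Dyer, Goldberg, Greenhill and Jerrum~\cite{DGGJ}. It is not known to have a polynomial-time algorithm, and many other counting problems are at least as hard. One of the main sources of tractable instances is expansion. On a bipartite expander a typical configuration is close to one of a few ground states, and the deviations can be handled by polymer models~\cite{JKP}. Jenssen, Perkins and Potukuchi~\cite{JPP} used graph containers to show that very little expansion is needed for independent sets: on $d$-regular graphs, expansion of order $\ln^2d/d$ gives an algorithm with running time $(n/\eps)^{O(d)}$.

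This raises three questions. How much expansion is really needed? Is the phenomenon special to independent sets? Must the exponent in the running time grow with $d$? We answer all three.

\subsection{Main results}

Throughout, $G$ is a $d$-regular bipartite graph with sides $X,Y$ of size $n$. Following~\cite{JPP}, we call $G$ a \emph{bipartite $\alpha$-expander} if $|N(S)|\ge(1+\alpha)|S|$ whenever $S$ lies in one side and $|S|\le n/2$.

An \emph{FPRAS} estimates $Z_G$ to relative error $\eps$, with probability at least $2/3$, in time $\poly(n,1/\eps)$. An \emph{FPTAS} does so deterministically. A \emph{polynomial-time sampling scheme} runs in time $\poly(n,1/\eps)$ and outputs a configuration whose law is within total variation distance $\eps$ of $\mu_G$. The spin system is fixed, and constants may depend on it but on nothing else.

\begin{theorem}\label{thmExpander}
For every spin system there are constants $C_1$ and $d_0$ with the following property. There are an FPRAS for $Z_G$ and a polynomial-time sampling scheme for $\mu_G$ on the class of all $d$-regular bipartite $\frac{C_1\ln d}{d}$-expanders with $d\ge d_0$. The degree may grow with $n$, and the polynomial does not depend on it. For each fixed $d\ge d_0$ there is also an FPTAS.
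\end{theorem}

Let $s_2$ be the second singular value of the biadjacency matrix. Tanner's bound~\cite{Tanner} gives expansion at least $(d^2-s_2^2)/(d^2+s_2^2)\ge(d-s_2)/d$, so the theorem applies whenever
\[
s_2\le d-C_1\ln d .
\]
For comparison, the algorithm of Galanis, Goldberg and Stewart~\cite{GGS} for general spin systems requires $s_2=O(d/\ln d)$. The theorem also applies to the hypercube, whose bipartite expansion is $\Omega(d^{-1/2})$ (see~\cite{GT06}).

Our second result shows that the hypothesis of Theorem~\ref{thmExpander} cannot be weakened by more than a constant factor without solving \#BIS.

\begin{theorem}\label{thmHard}
Fix any $d_0$. If there is an FPRAS for $i(G)$ on the class of all $d$-regular bipartite $\frac{\ln d}{12d}$-expanders with $d\ge d_0$, then there is an FPRAS for \#BIS.
\end{theorem}

The third result needs no expansion, and its proof is the starting point for Theorem~\ref{thmExpander}.

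\begin{theorem}\label{thmAll}
For every spin system there is a constant $C_2$ such that, on every $d$-regular bipartite graph with $d\ge1$, one can sample exactly from $\mu_G$ in expected time $C_2^{n/d}\poly(n)$. One can also estimate $Z_G$ to relative error $\eps$, with probability at least $2/3$, in time $C_2^{n/d}\poly(n,1/\eps)$. For independent sets one may take $C_2=2$.
\end{theorem}

For independent sets, \cite{JPP} obtained inverse-polynomial accuracy in time $\exp(O(n\ln^3d/d))$ without a sampler, and Carlson, Davies, Kolla and Potukuchi~\cite{CDKP} gave an FPRAS for $d=\Omega(n)$. Theorem~\ref{thmAll} gives an FPRAS for every spin system once $d=\Omega(n/\ln n)$.

\subsection{Background}

We do not decide whether \#BIS has an FPRAS. The fastest published algorithm for arbitrary bipartite graphs, due to Liu and Yin~\cite{LY}, runs in time $\exp(\widetilde O(n^{1/3}))$. For independent sets it beats Theorem~\ref{thmAll} when $d$ is well below $n^{2/3}$. It relies on log-supermodularity, which is not available for a general spin system. Another line of work treats the hard-core model at fugacities tending to zero with $d$, under stronger expansion~\cite{JMP,KOT,NP}. Since our spin system is fixed, those results are incomparable with ours. Narang~\cite{Narang} considers graphs of low threshold rank or high girth.

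Kahn~\cite{Kahn} and Galvin and Tetali~\cite{GT04} bounded partition functions of regular bipartite graphs by that of $K_{d,d}$. Lubetzky and Zhao~\cite{LZ} derived such bounds from Finner's generalization of H\"older's inequality~\cite{Finner}. We observe that this proof can be run one vertex at a time and so gives a rejection sampler, in the way that Huber~\cite{Huber} turned Bregman's bound into a sampler for perfect matchings.

Describing a set by the neighborhoods of a small fingerprint is the container method of Sapozhenko~\cite{Sap}. For general spin systems, entropy methods have been used to prove that typical configurations follow a dominant phase, by Engbers and Galvin~\cite{EG}, Peled and Spinka~\cite{PS}, and Jenssen and Keevash~\cite{JK}. The main new step here is Lemma~\ref{lemOneMap}. By tilting the activities along a matching, it extracts from one application of H\"older's inequality a loss proportional to the \emph{vertex} boundary between phases. The H\"older sampler then generates polymers inside containers, which removes $d$ from the exponent of the running time.

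The degree in our reduction grows with the input, so the following remains open.

\begin{question}
Does Theorem~\ref{thmHard} hold, with some constant in place of $1/12$, for each fixed large $d$?
\end{question}

\subsection{Outline}

Section~\ref{secWarmup} introduces the H\"older sampler and proves Theorem~\ref{thmAll}. Section~\ref{secContainers} proves the container lemmas. Section~\ref{secPolymers} defines the polymer models and gives an algorithm for them. Sections~\ref{secExpander} and~\ref{secHard} prove Theorems~\ref{thmExpander} and~\ref{thmHard}.

\section{Warm-up: an algorithm from H\"older's inequality}\label{secWarmup}

By rescaling, we assume that the largest entry of $H$ is $1$ and that $\sum_a\lam_a=1$. Write $\lam(A)=\sum_{a\in A}\lam_a$ and $\lam_*=\min_a\lam_a$. Fix $\theta\in(0,1)$ such that every entry of $H$ other than $1$ is at most $\theta$. For a set $\Omega$ of configurations, $w(\Omega)$ is its total weight.

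Given functions $\ell_x\colon[q]\to[0,\infty)$ for $x\in X$ and $f_y\colon[q]^{N(y)}\to[0,\infty)$ for $y\in Y$, put
\[
K_y=\sum_{z\in[q]^{N(y)}}f_y(z)^d\prod_{x\in N(y)}\ell_x(z_x),\qquad U=\prod_{y\in Y}K_y^{1/d}.
\]

\begin{lemma}\label{lemHolder}
Let $U_{x,a}$ be the value of $U$ when $\ell_x$ is replaced by $\ell_x\one_{\{a\}}$. Then $\sum_aU_{x,a}\le U$ for every $x\in X$. Consequently
\[
\sum_{\sigma\in[q]^X}\prod_x\ell_x(\sigma_x)\prod_yf_y(\sigma_{N(y)})\le U .
\]
\end{lemma}

\begin{proof}
Only the $d$ factors with $y\in N(x)$ change. Their new values $K_{y,a}$ satisfy $\sum_aK_{y,a}=K_y$, so H\"older's inequality gives $\sum_a\prod_{y\in N(x)}K_{y,a}^{1/d}\le\prod_{y\in N(x)}K_y^{1/d}$. Once every $\ell_x$ has been restricted to a single color $\sigma_x$, the value of $U$ is the summand indexed by $\sigma$. The second claim follows by iteration.
\end{proof}

Now suppose each vertex $v$ has a list $L_v\subseteq[q]$ of permitted colors, and take
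\begin{equation}\label{eqLists}
\ell_x(a)=\lam_a\one[a\in L_x],\qquad f_y(z)=\sum_{b\in L_y}\lam_b\prod_{x\in N(y)}H_{z_xb}.
\end{equation}

\begin{lemma}\label{lemSampler}
Suppose $U>0$. There is a polynomial-time algorithm that outputs each configuration $\sigma$ respecting the lists with probability $w(\sigma)/U$, and otherwise reports failure.
\end{lemma}

\begin{proof}
Go through the vertices $x\in X$. Give $x$ the color $a$ with probability $U_{x,a}/U$, computed for the current lists, and replace its list by $\{a\}$. With the remaining probability, fail. By Lemma~\ref{lemHolder} this is well defined. The probabilities telescope, so $\sigma_X$ is reached with probability $\prod_x\ell_x(\sigma_x)\prod_yf_y(\sigma_{N(y)})$ divided by the initial $U$. Finally, color each $y$ independently, in proportion to the terms of $f_y$.

To compute $K_y$, expand $f_y^d$ by the multinomial theorem. There are at most $(d+1)^q$ terms, and in each the sum over $z$ factorizes.
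\end{proof}

The probabilities here involve $d$th roots of rationals, which can be computed to any number of bits in polynomial time. Comparing them with a uniform random number whose bits are drawn as needed gives exact choices in expected polynomial time. Rounding instead gives a worst-case time bound with exponentially small error. We will not mention this again.

It remains to understand $K_y$. A \emph{biclique} is a pair $(A,B)$ of sets of colors with $H_{ab}=1$ for all $a\in A$ and $b\in B$. Let $\omega>0$ be the maximum of $\lam(A)\lam(B)$ over bicliques, so that $Z_G\ge\omega^n$. The maximizers $P=(A_P,B_P)$ are the \emph{phases}, and $\cP$ is the set of phases. Write $A^*=\{b:H_{ab}=1\text{ for all }a\in A\}$. By maximality $B_P=A_P^*$ and $A_P=B_P^*$. So either side determines a phase, and $B_P\subseteq B_{P'}$ implies $A_P\supseteq A_{P'}$.

For $z\in[q]^d$ put $\lam(z)=\prod_i\lam_{z_i}$ and $F(z)=\sum_b\lam_b\prod_iH_{z_ib}$. Given $\eta>0$, say that $z$ has \emph{type} $P$ if all its entries lie in $A_P$ and each color of $A_P$ occurs at least $\eta d$ times. If there is no such $P$, then $z$ is \emph{untyped}.

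\begin{lemma}\label{lemStar}
There are constants $\eta\in(0,1/q)$ and $\kappa>0$ such that the following hold for large $d$.
\begin{enumerate}
\item $\sum_{z\text{ untyped}}\lam(z)F(z)^d\le e^{-\kappa d}\omega^d$.
\item If $z$ has type $P$ and $b\notin B_P$, then $\prod_iH_{z_ib}\le\theta^{\eta d}$. Hence $F(z)^d\le(1+e^{-\kappa d})\lam(B_P)^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A\neq\emptyset$ be the set of colors occurring at least $\eta d$ times in $z$. If $b\notin A^*$, then $\prod_iH_{z_ib}\le\theta^{\eta d}$. So $F(z)\le\lam(A^*)+\theta^{\eta d}$, which gives (2).

Suppose $z$ is untyped. Either $(A,A^*)$ is not a phase, or it is a phase and $z$ contains a color $a\notin A$. In the second case some $b\in A^*$ has $H_{ab}\le\theta$, which lowers our bound on $F(z)$ by $(1-\theta)\lam_*$. In both cases
\[
\lam(A)F(z)\le(1-g)\omega+\theta^{\eta d}
\]
for a constant $g>0$ that does not depend on $\eta$. Fewer than $q\eta d$ entries of $z$ lie outside $A$. So the sum of $\lam(z)$ over all $z$ with a given $A$ is at most $\binom{d}{\le q\eta d}\lam_*^{-q\eta d}\lam(A)^d$. Taking $\eta$ small in terms of $g$ and summing over $A$ gives (1).
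\end{proof}

We fix this $\eta$ from now on.

\begin{proof}[Proof of Theorem~\ref{thmAll}]
Take all lists to be $[q]$. Lemma~\ref{lemStar} gives $K_y\le(|\cP|+1)\omega^d$ for large $d$, and $K_y\le1$ for every $d$. So $K_y\le C_2\omega^d$ for a constant $C_2$, and $U\le C_2^{n/d}\omega^n$. The algorithm of Lemma~\ref{lemSampler} therefore succeeds with probability $Z_G/U\ge C_2^{-n/d}$. Repeating it until it succeeds gives an exact sample. Its frequency of success in $O(C_2^{n/d}\eps^{-2})$ runs estimates $Z_G/U$. For independent sets, $K_y/\omega^d=(2^{d+1}-1)/2^d<2$.
\end{proof}

\section{Container lemmas}\label{secContainers}

In Sections~\ref{secContainers}--\ref{secExpander} we assume that $d$ is sufficiently large and that $G$ is a bipartite $\alpha$-expander with $\alpha\le1$. A set of vertices is \emph{$2$-linked} if it is connected when we join vertices at distance at most $2$. For any $S\subseteq X\cup Y$, regularity gives $|S|\le|N(S)|$.

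Fix a phase $P_0=(A_0,B_0)$. Its \emph{ground colors} are $A_0$ on $X$ and $B_0$ on $Y$. A \emph{defect} of a configuration is a vertex that does not have a ground color. For $Q\subseteq X$ let
\[
W(Q)=\{y\in Y:|N(y)\setminus Q|\le\eta d/2\}.
\]
Then $W(Q)\subseteq N(Q)$, and counting edges gives $|W(Q)|\le2|Q|$. Let $\Omega(Q)$ be the set of configurations whose defects lie in $Q\cup W(Q)$. It is described by lists, and we write $\ell_x$, $f_y$, $K_y$ and $U(Q)$ for the quantities given by~\eqref{eqLists}. For a configuration $\sigma$ and $y\in Y$, let $\tau(y)$ be the type of $\sigma_{N(y)}$, with $\tau(y)=*$ if it is untyped.

We need three facts. The first places every $2$-linked set in one of a few containers. The second makes the sampler efficient inside a container. The third shows that configurations which deviate substantially from a phase have small weight.

\begin{lemma}\label{lemContainers}
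For each vertex $v$ and integer $k$ there is a family $\cF(v,k)$ of at most $\exp(O(k\ln d/d))$ sets $\Phi$, which can be listed in time $\exp(O(k\ln d/d))\poly(n)$, with the following properties. Each $\Phi$ determines a set $Q(\Phi)\subseteq X$ of size at most $6k/\eta$. Each $2$-linked $\gamma\ni v$ with $|N(\gamma)|\le k$ has a fingerprint $\Phi(\gamma,v)\in\cF(v,k)$, whose set $Q$ satisfies $\gamma\subseteq Q\cup W(Q)$. Both maps are computable in polynomial time.
\end{lemma}

\begin{lemma}\label{lemEnvelope}
For every $Q\subseteq X$ we have $U(Q)\le\omega^n\exp(O(|Q|/d))$.
\end{lemma}

\begin{lemma}\label{lemMain}
There are constants $C,c>0$ such that the following hold for every $t\ge0$.
\begin{enumerate}
\item If $|Q|\le n/4$, then the configurations in $\Omega(Q)$ whose defects in $X$ have at least $t$ neighbors in total have weight at most $2\omega^n\exp(C|Q|\ln d/d-c\alpha t)$.
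\item The configurations with $|\{y:\tau(y)\ne P\}|\ge t$ for every phase $P$ have weight at most $2\omega^n\exp(Cn\ln d/d-c\alpha t)$.
\end{enumerate}
\end{lemma}

Since $H$ is symmetric, all three lemmas also hold with the roles of $X$ and $Y$ exchanged.

\begin{proof}[Proof of Lemma~\ref{lemContainers}]
Fix an order on the vertices and start with $\Phi=\{v\}$. While some vertex of $\gamma$ has more than $\eta d/2$ neighbors outside $N(\Phi)$, add the first such vertex to $\Phi$. Call the result $\Phi(\gamma,v)$. Since $N(\Phi)\subseteq N(\gamma)$, we have $|\Phi|\le2k/(\eta d)$.

Every vertex of $\gamma$ is within distance $2$ of $\Phi$. So $\Phi$ is connected in the graph joining vertices at distance at most $6$, which has degree at most $2d^6$. Let $\cF(v,k)$ consist of all connected sets in that graph which contain $v$ and have size at most $2k/(\eta d)$. Such a set of size $j$ is the trace of a walk from $v$ of length at most $2j$. This gives both the count and the listing algorithm.

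Let $Q(\Phi)$ consist of the $x\in X$ that lie in $N(\Phi)$ or have at most $\eta d/2$ neighbors outside $N(\Phi)$. Then $|Q|\le3|N(\Phi)|\le6k/\eta$. The stopping rule gives $\gamma\cap X\subseteq Q$ and $\gamma\cap Y\subseteq W(Q)$.
\end{proof}

Write $W=W(Q)$. For $y\in N(Q)$, call $z\in[q]^{N(y)}$ \emph{exceptional} if it is untyped, or if $y\notin W$ and $z$ has a type other than $P_0$. We claim that, after decreasing $\kappa$,
\begin{equation}\label{eqExceptional}
\sum_{z\text{ exceptional}}f_y(z)^d\prod_{x\in N(y)}\ell_x(z_x)\le e^{-\kappa d}\omega^d .
\end{equation}
Lemma~\ref{lemStar}(1) handles untyped $z$. Suppose $y\notin W$ and $z$ has type $P\ne P_0$. The list of $y$ is $B_0$. If $B_P\not\subseteq B_0$, then $f_y(z)\le\lam(B_P)-\lam_*+\theta^{\eta d}$. If $B_P\subseteq B_0$, then $A_P\supsetneq A_0$, and more than $\eta d/2$ neighbors of $y$ have the list $A_0$. In either case the type $P$ contributes at most $e^{-\Omega(d)}\omega^d$, which proves~\eqref{eqExceptional}.

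\begin{proof}[Proof of Lemma~\ref{lemEnvelope}]
If $y\notin N(Q)$, then $y$ and its neighbors are restricted to ground colors, so $K_y=\omega^d$. By~\eqref{eqExceptional} and Lemma~\ref{lemStar}(2), $K_y\le(1+2e^{-\kappa d})\omega^d$ for $y\in N(Q)\setminus W$, and $K_y\le(|\cP|+1)\omega^d$ for $y\in W$. Now use $|N(Q)|\le d|Q|$ and $|W|\le2|Q|$.
\end{proof}

To prove Lemma~\ref{lemMain}, we first guess the types. A \emph{phase map} is a function $\psi\colon Y\to\cP$ that equals $P_0$ outside $W$. A configuration is \emph{consistent} with $\psi$ if $\tau(y)\in\{\psi(y),*\}$ for all $y\in W$.

\begin{lemma}\label{lemFewMaps}
For every $\Omega\subseteq\Omega(Q)$ there is a family of $\exp(O(|Q|\ln d/d))$ phase maps such that the configurations of $\Omega$ consistent with at least one of them have weight at least $w(\Omega)/2$.
\end{lemma}

\begin{proof}
Put each vertex of $Q$ in $T$ independently with probability $p=6\ln d/(\eta d)$. Given the colors on $T$, guess that $y\in W$ has type $P$ if the set of colors on $N(y)\cap T$ is $A_P$. If there is no such $P$, guess $P_0$.

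Suppose $\tau(y)=P$. Each color of $A_P$ occurs at least $\eta d/2$ times on $N(y)\cap Q$, so the guess is wrong with probability at most $qe^{-p\eta d/2}=qd^{-3}$. Let $r=4qd^{-3}|W|$. By Markov's inequality, for each fixed configuration, with probability at least $1/2$ we have $|T|\le4p|Q|$ and at most $r$ typed vertices are guessed wrongly. Hence a single $T$ achieves this for half of the weight of $\Omega$.

Take all maps obtained by coloring this $T$ and then changing at most $r$ guesses. Their number is at most
\[
q^{|T|}\sum_{j\le r}\binom{|W|}{j}|\cP|^j\le q^{4p|Q|}\,d^{3r}\,(1+|\cP|d^{-3})^{|W|}=\exp(O(|Q|\ln d/d)).\qedhere
\]
\end{proof}

For a phase map $\psi$ and a configuration $\sigma$, define
\[
\Delta(\psi)=\min_{P\in\cP}|\{y\in Y:\psi(y)\ne P\}|,\qquad I(\sigma)=\{y\in N(Q):\tau(y)\ne\psi(y)\}.
\]

\begin{lemma}\label{lemOneMap}
There are constants $\beta\ge c>0$ such that for every phase map $\psi$,
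\[
\sum_{\substack{\sigma\in\Omega(Q)\\ \text{consistent with }\psi}}w(\sigma)e^{\beta|I(\sigma)|}\le\omega^n\exp\bigl(|Q|/d-c\alpha\Delta(\psi)\bigr).
\]
\end{lemma}

\begin{proof}
We choose a color $a$ that many vertices allow and many forbid, penalize its use next to the vertices that forbid it, and apply Lemma~\ref{lemHolder}.

\medskip
\noindent\textbf{Step 1: choosing the penalties.}
For each color $a$ let $S_a=\{y:a\notin A_{\psi(y)}\}$. Let $A$ be the set of colors with $|S_a|<n/2$. At most one phase has $A_P=A$, so at least $\Delta(\psi)$ vertices have $A_{\psi(y)}\ne A$. Each of them is in the minority for some color. So there is a color $a$ for which $S=S_a$ satisfies
\[
\min\{|S|,n-|S|\}\ge\Delta(\psi)/q .
\]
For $x\in X$ let $h_x=|N(x)\setminus S|/d$. Let $M$ be a maximal matching in $G$ between $\{x:h_x\ge1/2\}$ and $S$, and put
\[
r_x=1-h_x+\one[x\text{ is matched by }M]\in[0,2].
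\]

Suppose $\sigma\in\Omega(Q)$ and $\sigma_x=a$. Every $y\in N(x)\cap S$ has $\tau(y)\ne\psi(y)$. It also lies in $N(Q)$: otherwise $\psi(y)=P_0$ and $x\notin Q$, so that $a\in A_0$ and $y\notin S$. Hence $N(x)\cap S\subseteq I(\sigma)$. Counting edges into $I(\sigma)$, and using that $M$ is a matching, we get
\begin{equation}\label{eqCharge}
\sum_{x:\,\sigma_x=a}r_x\le2|I(\sigma)| .
\end{equation}

\medskip
\noindent\textbf{Step 2: using expansion.}
Every $S'\subseteq Y$ satisfies
\begin{equation}\label{eqIso}
|N(S')|-|S'|\ge\tfrac{\alpha}{2}\min\{|S'|,n-|S'|\}.
\end{equation}
For $|S'|\le n/2$ this follows from the definition. For larger $S'$, the set $X\setminus N(S')$ has size less than $n/2$ and all its neighbors lie in $Y\setminus S'$. So its size is at most $(n-|S'|)/(1+\alpha)$, which gives~\eqref{eqIso}.

Let $S'$ be the set of unmatched vertices of $S$. Put $X'=\{x:h_x<1/2\}$ and $J=\sum_xh_x(1-h_x)$. By the maximality of $M$, we have $|N(S')|\le|X'|+|M|$. Also
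\[
|S|=\sum_x(1-h_x)\ge|X'|-\sum_{x\in X'}h_x\ge|X'|-2J .
\]
Thus $|N(S')|-|S'|\le2J+2|M|$. On the other hand, \eqref{eqIso} bounds this difference below by $\frac{\alpha}{2}(\Delta(\psi)/q-|M|)$. Since $\alpha\le1$, we conclude that
\begin{equation}\label{eqLoss}
\sum_xh_xr_x\ge J+\frac{|M|}{2}\ge\frac{\alpha\Delta(\psi)}{10q}.
\end{equation}

\medskip
\noindent\textbf{Step 3: H\"older's inequality.}
Let $\beta=\min\{\kappa/8,1/2\}$. Obtain $\ell'_x$ from $\ell_x$ by multiplying the value at $a$ by $e^{-\beta r_x}$. For $y\in N(Q)$, obtain $f'_y$ from $f_y$ as follows: keep the value if $z$ has type $\psi(y)$, multiply it by $e^{3\beta}$ if $z$ is exceptional, and set it to zero otherwise. For $y\notin N(Q)$ let $f'_y=f_y$.

In a consistent configuration, every $y\in I(\sigma)$ has an exceptional neighborhood. So by~\eqref{eqCharge}, the sum in the lemma is at most $\sum_{\sigma_X}\prod_x\ell'_x(\sigma_x)\prod_yf'_y(\sigma_{N(y)})$. By Lemma~\ref{lemHolder} this is at most $\prod_y(K'_y)^{1/d}$, where $K'_y$ is computed from $\ell'$ and $f'$.

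If $y\notin S$, then $a\in A_{\psi(y)}$. Since $\beta r_x\le1$, in this case
\[
\sum_{a'\in A_{\psi(y)}}\ell'_x(a')\le\lam(A_{\psi(y)})-\lam_*(1-e^{-\beta r_x})\le\lam(A_{\psi(y)})\,e^{-\lam_*\beta r_x/2}.
\]
Put $E_y=\exp(-\frac{\lam_*\beta}{2}\sum_{x\in N(y)}r_x)$ for $y\notin S$, and $E_y=1$ for $y\in S$. Note that $E_y\ge e^{-\beta d}$. For $y\notin N(Q)$ we obtain $K'_y\le\omega^dE_y$. For $y\in N(Q)$, Lemma~\ref{lemStar}(2) and~\eqref{eqExceptional} give
\[
K'_y\le(1+e^{-\kappa d})\omega^dE_y+e^{(3\beta-\kappa)d}\omega^d\le(1+2e^{-\kappa d/2})\,\omega^dE_y .
\]
Since $|N(Q)|\le d|Q|$, it follows that
\[
\prod_y(K'_y)^{1/d}\le\omega^n\exp\Bigl(2e^{-\kappa d/2}|Q|-\frac{\lam_*\beta}{2}\sum_xh_xr_x\Bigr).
\]
By~\eqref{eqLoss}, the lemma holds with $c=\lam_*\beta/(20q)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemMain}]
In (2) take $Q=X$, so that $W=Y$ and $\Omega(Q)$ contains all configurations. In both parts, we claim that every configuration under consideration satisfies $|I(\sigma)|+\Delta(\psi)\ge t$ for every phase map $\psi$. In (2) this is immediate. In (1) we have $|W|\le n/2$, so $\Delta(\psi)=|\{y:\psi(y)\ne P_0\}|$. A neighbor $y$ of a defect in $X$ lies in $N(Q)$ and has $\tau(y)\ne P_0$. So either $y\in I(\sigma)$ or $\psi(y)\ne P_0$, and the claim follows.

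Since $\beta\ge c\alpha$, Lemma~\ref{lemOneMap} shows that those configurations consistent with a given $\psi$ have weight at most $\omega^n\exp(|Q|/d-c\alpha t)$. Now sum over the family from Lemma~\ref{lemFewMaps}.
\end{proof}

\section{Polymer models}\label{secPolymers}

We now choose the remaining constants. First take $\delta\in(0,\eta/24]$ so small that the following holds for some constant $c'>0$.
\begin{itemize}
\item[($\star$)] If $\lam(A)\lam(B)<\omega$, then the configurations that use colors from $A$ on $X$ and from $B$ on $Y$, except at up to $2\delta n$ vertices, have weight at most $e^{-c'n}\omega^n$.
\end{itemize}
This is possible because that weight is at most $u^{-2\delta n}(\lam(A)+u)^n(\lam(B)+u)^n$ for every $u\in(0,1)$, and we may choose $u$ small and then $\delta$ small. Next take $C_1$ large, and then $d_0$ large. Set
\[
\alpha=C_1\ln d/d,\qquad\rho=c\alpha/4 .
\]
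We may assume that $\rho\ge20\ln d/d$, so that
\begin{equation}\label{eqSum}
\sum_{k\ge d}ke^{-\rho k/2}\le d^{-3}.
\end{equation}

Fix a phase $P_0$. A \emph{polymer} $\xi$ is a nonempty $2$-linked set $\gamma$ together with a non-ground color for each of its vertices. Its \emph{size} is $|\xi|=|N(\gamma)|$, which is at least $d$. Its weight $w_\xi$ is $\omega^{-n}$ times the weight of the configurations that have defect set $\gamma$ with these colors. Two polymers are \emph{compatible} if their vertex sets are at distance at least $3$. Otherwise we write $\xi\nsim\xi'$.

The defects of a configuration form a family $\Gamma$ of pairwise compatible polymers. Given $\Gamma$, the colors of the other vertices are independent, because an edge between two ground colors has weight $1$. Each of those vertices is adjacent to at most one polymer. Hence the configurations giving rise to $\Gamma$ have total weight $\omega^n\prod_{\xi\in\Gamma}w_\xi$, and we can sample among them in polynomial time.

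\begin{lemma}\label{lemPeierls}
For every vertex $v$ and every $k\le\delta n$, the polymers of size $k$ containing $v$ have total weight at most $e^{-\rho k}$.
\end{lemma}

\begin{proof}
We may assume $k\ge d$. One of $N(\gamma\cap X)$ and $N(\gamma\cap Y)$ has size at least $k/2$. By symmetry we treat the first case, at the cost of a factor $2$. By Lemma~\ref{lemContainers}, the configurations in question lie in $\Omega(Q(\Phi))$ for some $\Phi\in\cF(v,k)$, and $|Q(\Phi)|\le6k/\eta\le n/4$. Lemma~\ref{lemMain}(1) bounds the total by $4\exp(O(k\ln d/d)-c\alpha k/2)$. The implied constant does not depend on $C_1$, so this is at most $e^{-\rho k}$ when $C_1$ is large.
\end{proof}

For $K\le\delta n$, let
\[
\Xi_{P_0}(K)=\sum_\Gamma\prod_{\xi\in\Gamma}w_\xi ,
\]
where $\Gamma$ runs over compatible families of polymers of size at most $K$. Let $\nu$ be the corresponding probability measure on families. At most $3d|\xi|$ vertices lie within distance $2$ of $\xi$. So Lemma~\ref{lemPeierls} and~\eqref{eqSum} give
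\begin{equation}\label{eqKP}
\sum_{\xi'\nsim\xi,\ |\xi'|\le K}w_{\xi'}|\xi'|e^{\rho|\xi'|/2}\le3d^{-2}|\xi| .
\end{equation}

\subsection*{Counting and sampling}

We use a birth and death chain on polymers, as in~\cite{FFG,CGGPSV}. Listing all polymers of size $K$ would be too slow, so we generate them inside containers instead.

\begin{lemma}\label{lemPolymerAlg}
In time $\exp(O(K\ln d/d))\poly(n,1/\eps)$ one can sample from $\nu$ to within total variation distance $\eps$. In the same time one can estimate $\Xi_{P_0}(K)$ to relative error $\eps$, with probability at least $1-\eps$.
\end{lemma}

\begin{proof}
The \emph{root} of a polymer is its first vertex. List all pairs $(v,\Phi)$ with $\Phi\in\cF(v,K)$, and let $R$ be the sum of $U(Q(\Phi))/\omega^n$ over these pairs. By Lemmas~\ref{lemContainers} and~\ref{lemEnvelope}, $R\le2n\exp(O(K\ln d/d))$. Put $R'=R+2n$. One step of the chain makes one of the following moves.
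\begin{enumerate}
\item For each vertex $v$, with probability $1/R'$: delete the polymer with root $v$, if there is one.
\item For each pair $(v,\Phi)$, with probability $U(Q(\Phi))/(\omega^nR')$: run the algorithm of Lemma~\ref{lemSampler} on $\Omega(Q(\Phi))$. Suppose it returns a configuration whose defects form a single polymer $\xi$, with vertex set $\gamma$, root $v$, size at most $K$, and $\Phi(\gamma,v)=\Phi$. Then propose $\xi$, and add it if it is compatible with all current polymers.
\end{enumerate}
Each polymer of size at most $K$ belongs to exactly one pair $(v,\Phi)$, so it is proposed with probability exactly $w_\xi/R'$. The chain is therefore reversible with respect to $\nu$.

Let the distance between two families be the total size of their symmetric difference. This is the path metric for single additions and deletions, and its diameter is at most $4n$. Run the chain from $\Gamma$ and from $\Gamma\cup\{\xi\}$ with the same random choices. The distance falls by $|\xi|$ with probability $1/R'$. It can rise only when some $\xi'\nsim\xi$ is proposed, and then by at most $|\xi'|$. By~\eqref{eqKP}, its expected change is at most $-|\xi|/(2R')$. Path coupling~\cite{BD} shows that $O(R'\ln(n/\eps))$ steps from the empty family give the required sample.

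For counting, let $\Xi_j$ be the partition function restricted to polymers whose roots are among the first $j$ vertices, so that $\Xi_0=1$ and $\Xi_{2n}=\Xi_{P_0}(K)$. The same chain and analysis apply to each restricted model. The ratio $\Xi_{j-1}/\Xi_j$ is the probability, in the $j$th model, that no polymer is rooted at the $j$th vertex. It is at least $1/2$ by Lemma~\ref{lemPeierls}. So polynomially many samples estimate all these ratios to relative error $\eps/(10n)$, and we multiply the estimates.
\end{proof}

\section{An algorithm for expander graphs: proof of Theorem~\ref{thmExpander}}\label{secExpander}

It remains to show that the polymer models of the different phases account for almost all of $Z_G$, with almost no overlap. Let $\Omega_P(K)$ be the set of configurations all of whose polymers with respect to $P$ have size at most $K$. Thus $w(\Omega_P(K))=\omega^n\Xi_P(K)$. Let $m(\sigma)$ be the number of phases $P$ with $\sigma\in\Omega_P(K)$.

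\begin{lemma}\label{lemApprox}
There is a constant $c''>0$ such that the following holds. If $K=\min\{K_0,\delta n\}$, then
\[
\sum_\sigma w(\sigma)\,|m(\sigma)-1|\le\bigl(2|\cP|ne^{-\rho K_0/2}+e^{-c''\alpha n}\bigr)Z_G .
\]
\end{lemma}

\begin{proof}
Let $\cC_P$ be the set of configurations whose defects with respect to $P$ have at most $\delta n$ neighbors in total. Equivalently, the sizes of their polymers sum to at most $\delta n$. We compare $\Omega_P(K)$ with $\cC_P$, and then show that the sets $\cC_P$ nearly partition the configurations.

Both $\Omega_P(K)$ and $\cC_P$ lie in $\Omega_P(\delta n)$. Consider the polymer measure on this larger set. A given polymer $\xi$ is present with probability at most $w_\xi$. By Lemma~\ref{lemPeierls} and~\eqref{eqSum}, a polymer of size greater than $K$ is therefore present with probability at most $2ne^{-\rho K_0/2}$. Next, increasing each weight $w_\xi$ by $w'_\xi\ge0$ multiplies the partition function by at most $\exp(\sum_\xi w'_\xi)$. Apply this to the new weights $w_\xi e^{\rho|\xi|/2}$ and use Markov's inequality. The sizes sum to more than $\delta n$ with probability at most $\exp(2nd^{-3}-\rho\delta n/2)$. Hence
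\begin{equation}\label{eqSymDiff}
w\bigl(\Omega_P(K)\,\triangle\,\cC_P\bigr)\le\bigl(2ne^{-\rho K_0/2}+e^{-\rho\delta n/4}\bigr)Z_G .
\end{equation}

If $P\ne P'$, then $\lam(A_P\cap A_{P'})\lam(B_P\cap B_{P'})<\omega$. So ($\star$) gives $w(\cC_P\cap\cC_{P'})\le e^{-c'n}\omega^n$.

Finally we bound the weight outside $\bigcup_P\cC_P$. Apply Lemma~\ref{lemMain}(2) on both sides with $t=\delta n/2$. For large $C_1$, all configurations outside a set of weight $4\omega^ne^{-c\alpha\delta n/4}$ have phases $P,P'$ with the following properties.
\begin{itemize}
\item All but $\delta n/2$ vertices of $Y$ see exactly the colors $A_P$ in their neighborhood, each at least $\eta d$ times.
\item All but $\delta n/2$ vertices of $X$ see exactly the colors $B_{P'}$ in their neighborhood, each at least $\eta d$ times.
\end{itemize}
In such a configuration, the vertices of $X$ colored outside $A_P$ and the vertices of $Y$ colored outside $B_{P'}$ have at most $\delta n$ neighbors in total. In particular there are at most $\delta n$ of them. If $P=P'$, the configuration lies in $\cC_P$.

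Suppose $P\ne P'$. If $(A_P,B_{P'})$ is a biclique, then it is not a phase, and ($\star$) applies. Otherwise there are $a\in A_P$ and $b\in B_{P'}$ with $H_{ab}\le\theta$. Counting edges shows that at least $\eta(1-\delta/2)n$ vertices of $Y$ have color $b$. At least $\eta n/2$ of them have $\eta d$ or more neighbors of color $a$. These configurations therefore have total weight at most $\theta^{\eta^2dn/2}\le e^{-n}\omega^n$.

The lemma follows by adding these bounds to~\eqref{eqSymDiff} and using $Z_G\ge\omega^n$. Constant factors are absorbed because $\alpha n\ge C_1\ln d$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmExpander}]
If $e^{-c''\alpha n}>\eps/10$, then $n/d\le\alpha n=O(\ln(10/\eps))$, and the algorithms of Theorem~\ref{thmAll} run in time $\poly(n,1/\eps)$.

Otherwise, take $K_0=\lceil(2/\rho)\ln(20|\cP|n/\eps)\rceil$ and $K=\min\{K_0,\delta n\}$. By Lemma~\ref{lemApprox}, $\omega^n\sum_P\Xi_P(K)$ is within relative error $\eps/5$ of $Z_G$. Moreover, the law proportional to $w(\sigma)m(\sigma)$ is within total variation distance $\eps/5$ of $\mu_G$. Since $\rho\ge20\ln d/d$, we have
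\[
\exp(O(K\ln d/d))=\poly(n,1/\eps),
\]
with an exponent independent of $d$. So Lemma~\ref{lemPolymerAlg}, run with accuracy $\eps/(10|\cP|)$, estimates all the $\Xi_P(K)$ in polynomial time. This gives the FPRAS. To sample, choose $P$ in proportion to these estimates, draw a family of polymers using Lemma~\ref{lemPolymerAlg}, and color the remaining vertices independently from their conditional distributions.

Now let $d$ be fixed. In the first case above, $n=O_d(\ln(10/\eps))$ and we enumerate all configurations. In the second case, \eqref{eqKP} implies the Koteck\'y--Preiss condition~\cite{KP}
\[
\sum_{\xi'\nsim\xi}w_{\xi'}e^{f(\xi')+g(\xi')}\le f(\xi),\qquad f(\xi)=g(\xi)=\rho|\xi|/4 .
\]
Our polymers are colored connected sets in a graph of bounded degree. Each has at most $|\xi|$ vertices, and its weight is computable in polynomial time. In this setting, truncating the cluster expansion of $\ln\Xi_P(K)$ at total size $O_d(\ln(n/\eps))$ gives additive error $\eps/10$, and the truncated series can be computed deterministically in time $(n/\eps)^{O_d(1)}$; see~\cite{HPR,JKP}. This gives the FPTAS.
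\end{proof}

\section{Hardness below the threshold: proof of Theorem~\ref{thmHard}}\label{secHard}

The idea is that a copy of $K_{d,d}$ attached by a small multiple of $\ln d$ edges leaves its phase with probability a small negative power of $d$. Enough such copies can imitate one vertex of an arbitrary bipartite graph.

Let $G_0$ be a bipartite graph with sides $L,R$ and $n_0$ vertices, and let $\eps\in(0,1)$. We may assume that $R$ is nonempty and contains no isolated vertices. Let $d=\lceil(C_3n_0/\eps)^{20}\rceil$ for a large constant $C_3$. Let $t$ be the largest integer with $(4/3)^t\le d^{1/10}$, so that $t\ge\frac13\ln d$. Put $p=(3/4)^t=\Theta(d^{-1/10})$ and $k=\lceil\log_2d\rceil$. Let $g$ be the least integer with $(1+p)^g\ge2$, so that $g\le1/p$.

\subsection*{The construction}

Take $b=g|R|+1$ disjoint copies of $K_{d,d}$, called \emph{blocks}, each with a left and a right side. One block is the \emph{core}. The others are \emph{gadgets}, $g$ for each $r\in R$. Identify $L$ with a set of right vertices of the core, called \emph{terminals}.

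To \emph{link} a gadget to a right vertex $y$ of the core, choose three previously unused vertices: a left vertex $u$ and a right vertex $v$ of the gadget, and a left vertex $x$ of the core. Then replace the edges $uv,xy$ by $uy,xv$. Link each gadget of $r$ exactly $k$ times to each terminal in $N_{G_0}(r)$. Also link it once to each of $t$ \emph{private} right vertices of the core, which are not terminals and are used for no other link.

The resulting graph $G$ is simple, bipartite and $d$-regular, with $n=bd$. Both $b$ and the total number of links are at most $\sqrt d$. In particular, every vertex is adjacent to all but at most $\sqrt d$ vertices of the opposite side of its block.

\begin{lemma}\label{lemHardExp}
The graph $G$ is a bipartite $\frac{t}{4d}$-expander.
\end{lemma}

\begin{proof}
Let $S$ lie in one side of $G$, with $|S|\le bd/2$. Suppose a block meets $S$ in a nonempty set $S'$. Its \emph{surplus} is the number of neighbors of $S'$ in the block, minus $|S'|$. The surplus equals $d-|S'|$ if $|S'|>d/2$, and it is at least $d/3$ otherwise. The quantity $|N(S)|-|S|$ is at least the sum of the surpluses plus the number of neighbors of $S$ in blocks that $S$ misses.

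Call a gadget \emph{full} if it contains at least $d-t/2$ vertices of $S$. A gadget that meets $S$ and is not full has surplus at least $t/2$. The private links join each side of each gadget to the core by a matching of size $t$, and all these matchings are vertex-disjoint.

Suppose $S$ misses the core. Then each full gadget supplies at least $t/2$ neighbors of its own in the core. So every gadget meeting $S$ contributes at least $t/2$, and $|N(S)|-|S|\ge t|S|/(2d)$.

Suppose $S$ meets the core in at most $d/2$ vertices. Then the core alone has surplus at least $d/3\ge tb\ge t|S|/d$.

Finally, suppose $S$ contains more than $d/2$ vertices of the core. For a gadget missed by $S$, consider the $t$ matching edges whose core end is on the same side as $S$. If that end is in $S$, the edge gives a neighbor of $S$ in the gadget. If not, that end adds one to the surplus of the core. So every gadget that is not full contributes at least $t/2$. At most $0.6b$ gadgets are full, so at least $b/4$ are not. Hence $|N(S)|-|S|\ge tb/8\ge t|S|/(4d)$.
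\end{proof}

\begin{lemma}\label{lemHardCount}
We have $2^{-bd}\,i(G)=(1+O(n_0p))\bigl(1+2^{-|L|}i(G_0)\bigr)$.
\end{lemma}

\begin{proof}
Let $Z'$ count the ways to choose one side of each block and then an independent set contained in the chosen sides. An independent set is counted exactly once, unless in some block it uses both sides or neither. In such a block it has at most $\sqrt d$ vertices on each side, which leaves at most $(d+1)^{2\sqrt d}$ possibilities. Every block has at most $2^{d+2}$ possibilities in all. Therefore
\[
|i(G)-Z'|\le b\,2^b(d+1)^{2\sqrt d}\,2^{(d+2)(b-1)}\le2^{bd-d/2}.
\]
Now $2^{-bd}Z'$ is the sum, over all choices of sides, of the probability that a uniformly random subset of the chosen sides is independent.

Suppose the core chooses its left side. A gadget choosing its left side causes no conflict. A gadget with $j$ links choosing its right side avoids conflict with probability $(3/4)^j$, independently of the other gadgets. Since $j\ge t+k$, we have $(3/4)^j\le p^2$. There are at most $n_0/p$ gadgets, so this case contributes $1+O(n_0p)$.

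Suppose the core chooses its right side, and condition on the set $S\subseteq L$ of occupied terminals. A gadget choosing its right side causes no conflict. A gadget of $r$ choosing its left side avoids conflict with probability $p\,2^{-k|S\cap N_{G_0}(r)|}$, again independently. This case contributes
\[
2^{-|L|}\sum_{S\subseteq L}\prod_{r\in R}\bigl(1+p\,2^{-k|S\cap N_{G_0}(r)|}\bigr)^g .
\]
The factor for $r$ is $2+O(p)$ if $r$ has no neighbor in $S$, and $1+O(1/d)$ otherwise. Since $i(G_0)=\sum_{S\subseteq L}2^{|R\setminus N_{G_0}(S)|}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmHard}]
The graph $G$ can be built in time $\poly(n_0,1/\eps)$. By Lemma~\ref{lemHardExp} it is a bipartite $\frac{\ln d}{12d}$-expander, and $d\ge d_0$ if $C_3$ is large. Moreover $n_0p=O(\eps/C_3)$ and $2^{-|L|}i(G_0)\ge1$. So by Lemma~\ref{lemHardCount}, if $\widehat Z$ estimates $i(G)$ to relative error $\eps/10$, then $2^{|L|}(2^{-bd}\widehat Z-1)$ estimates $i(G_0)$ to relative error $\eps$.
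\end{proof}

\end{document}
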